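\documentclass[a4paper]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremIntro}{Main Theorem}
\newtheorem*{corollaryIntro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
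\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{On the contact transformation group\\ of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the contact version of the Smale conjecture for lens spaces: the group
of contact transformations of a standard lens space is weakly homotopy
equivalent to its subgroup of unitary transformations. This was known for the
sphere and, for the other lens spaces, on connected components. The main step is
a discretization argument for convex surfaces which shows that a certain ordered
set of solid tori is contractible. It allows us to compare an arbitrary lens
space with the sphere.
\end{abstract}

This paper deals with contact transformations of lens spaces. Let $p\ge1$ and
$q$ be coprime integers, let $C\subset\U(2)$ be the cyclic group generated by
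$(z_1,z_2)\mapsto(e^{2i\pi/p}z_1,e^{2i\pi q/p}z_2)$, and set
$L=L(p,q)=\SS^3/C$. The complex tangencies of $\SS^3$ descend to the
\emph{standard} contact structure $\xi_0$ on $L$. Up to isotopy and
coorientation, it is the only universally tight contact structure on $L$
\cite{Gir00,Hon00}. These manifolds are the links of cyclic quotient
singularities, and $L(2,1)$ is the unit cotangent bundle of the $2$-sphere.

The Smale conjecture for lens spaces, now a theorem \cite{Hat83,HKMR12,BK19},
says that the diffeomorphism group of $L$ is homotopy equivalent to the isometry
group of the round metric. We address the same question for the group
$\D(L;\xi_0)$ of diffeomorphisms which preserve $\xi_0$ and its coorientation.
The isometries in this group form the compact Lie group
\[ \cU=N_{\U(2)}(C)/C, \]
where $N_{\U(2)}(C)$ is the normalizer of $C$. It equals $\U(2)/C$ if
$q\equiv1 \pmod p$. Otherwise it is a $2$-torus, extended by $\ZZ/2\ZZ$ when
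$q^2\equiv1\pmod p$.

\begin{theoremIntro}[Theorems \ref{thm:CS} and \ref{thm:group}]
Let $L=L(p,q)$ be any lens space. Then:
\begin{itemize}
\item
The space $\CS$ of contact structures isotopic to $\xi_0$ is weakly contractible
if $q\not\equiv-1\pmod p$. It is weakly homotopy equivalent to $\SS^2$ if
$q\equiv-1\pmod p$.
\item
The inclusion $\cU\to\D(L;\xi_0)$ is a weak homotopy equivalence.
\end{itemize}
\end{theoremIntro}

The case $p=1$ is a theorem of Y.~Eliashberg and N.~Mishachev \cite{EM21}, and
our proof uses it. For $p\ge2$, the group $\pi_0\D(L;\xi_0)$ was computed by
H.~Min \cite{Min22}; for $L(2,1)$ this computation is attributed in \cite{GM17}
to unpublished work of M.~Fraser. E.~Fern\'andez, J.~Mart\'inez-Aguinaga and
F.~Presas \cite{FMP20} found the homotopy type of the contact transformation
group for $\SS^1\times\SS^2$, for standard handlebodies and for Legendrian circle
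bundles with boundary. Fern\'andez and Min \cite{FM23} extended the last result
to Legendrian Seifert fibrations with boundary. To our knowledge, no higher
homotopy group of $\D(L;\xi_0)$ had been determined for $p\ge2$.

Here are two consequences of the theorem.

\begin{corollaryIntro}[Corollary \ref{cor:sphere}]
The contact transformation group of the unit cotangent bundle of $\SS^2$ is
weakly homotopy equivalent to the subgroup $\SO(3)\times\SO(2)$ generated by the
rotations of $\SS^2$ and the geodesic flow.
\end{corollaryIntro}

\begin{corollaryIntro}[Corollary \ref{cor:legendrian}]
Let $\Lambda\subset(L,\xi_0)$ be a Legendrian core of a Heegaard solid torus with
maximal twisting. Its connected component in the space of Legendrian embeddings
is weakly homotopy equivalent to $\U(2)/C$ if $q\equiv1\pmod p$ and to $\TT^2$
otherwise.
\end{corollaryIntro}

The method comes from the work of E.~Giroux and P.~Massot on Legendrian circle
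bundles \cite{GM17}. They use natural fibrations to reduce the study of contact
transformations to the connectedness of spaces of convex surfaces. They prove
connectedness by V.~Colin's discretization technique \cite{Col97}, which replaces
an isotopy by a sequence of disjoint convex surfaces, together with the
classification of tight contact structures on the pieces between them. A lens
space has no incompressible surface, so we remove one of its two core circles and
discretize families of meridian disks and annuli in what remains. The surfaces
obtained carry bypasses, and these yield smaller solid tori. As in
\cite[Section~3]{GM17}, extra dividing curves appear along the way. We keep them,
and control them through relative Euler classes. The outcome is a description of
$\CS$ by pieces which do not depend on $p$ and $q$, and whose homotopy type can
therefore be read off from the sphere. The idea of working with the cores of the
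Heegaard solid tori is already central in \cite{Min22}.

We do not treat virtually overtwisted contact structures on lens spaces, nor
spherical space forms with noncyclic fundamental group.

\section{Fibrations and open covers}\label{sec:tools}

Contact structures are positive and cooriented. The words \emph{equivalence} and
\emph{contractible} refer to weak homotopy type, and an ordered set is identified
with its nerve. Families are taken to be smooth, and a \emph{fibration} is a map
with the homotopy lifting property for such families. We use the theory of convex
surfaces and bypasses as it is presented in \cite{Gir91,Hon00}.

By Gray's theorem, the map $\phi\mapsto\phi_*\xi$ is a fibration from the
diffeomorphism group of a compact manifold, relative to the boundary, onto the
orbit of $\xi$ \cite[Lemma~1.1]{GM17}. The next lemma is Giroux's flexibility
theorem with parameters; compare \cite{Gir01} and \cite[Section~1]{GM17}.

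\begin{lemma}\label{lem:fibration}
Let $M$ be a compact $3$-manifold.
\begin{itemize}
\item[(a)]
Let $X\subset\Int M$ be a compact domain. Restriction to $X$ is a fibration from
the space of contact structures on $M$ for which $\partial X$ is convex to the
space of contact structures on $X$ with convex boundary.
\item[(b)]
Let $S$ be a closed surface whose components lie in $\Int M$ or in $\partial M$.
Taking the characteristic foliation is a fibration from the space of contact
structures for which $S$ is convex to the space of foliations on $S$ which admit
a dividing set.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\xi_{k,t}$, $t\in[0,1]$, be a family of contact structures on $X$ with
convex boundary, and suppose that the $\xi_{k,0}$ have been extended to $M$.
Choose a family of contact vector fields pointing out of $X$. They define
completions $\widehat X_{k,t}=X\cup(\partial X\times[0,\infty))$ whose ends are
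invariant under translation. Extending the vector fields with $t=0$ to $M$ embeds
$\widehat X_{k,0}$ in $(M,\xi_{k,0})$. The Gray vector field of the path
$t\mapsto\widehat X_{k,t}$ is invariant in the end, hence complete. It gives
contact embeddings $(X,\xi_{k,t})\to(M,\xi_{k,0})$ starting from the inclusion.
Extend them to isotopies of $M$ and pull back $\xi_{k,0}$.

(b) A family of foliations with dividing sets is induced by a family of
$\RR$-invariant contact structures on $S\times\RR$. Apply the same argument in an
invariant neighborhood of $S$, after completing $M$ along $S\cap\partial M$.
\end{proof}

As usual, the fibers of these maps are equivalent to the spaces of contact
structures with a prescribed germ along $X$ or along $S$.

We shall pass from spaces to ordered sets by means of two general facts.

\begin{proposition}\label{prop:covers}
\leavevmode
\begin{itemize}
\item[(a)] \emph{(\cite[Theorem~A.3.1]{Lur17})}
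Let $(U_\tau)_{\tau\in P}$ be a monotone family of open subsets of a space $X$,
indexed by an ordered set. If $\{\tau\in P: x\in U_\tau\}$ is contractible for
each $x\in X$, then the map $\hocolim_\tau U_\tau\to X$ is an equivalence.
\item[(b)] \emph{(\cite[Corollary~1.8]{Qui78})}
Let $P,Q$ be ordered sets and $R\subset P\times Q$ a subset which contains all
elements smaller than any of its elements. If all the fibers of both projections
$R\to P$ and $R\to Q$ are contractible, then $P$ and $Q$ are equivalent.
\end{itemize}
\end{proposition}

We also use the theorem of Hatcher and Ivanov \cite{Hat76,Hat83}: in a solid
torus or a thickened torus, the embeddings isotopic to a meridian disk or to an
essential annulus, relative to the boundary, form a contractible space. Finally,
here are the known results on families of contact structures that we need.

\begin{theorem}[\cite{EM21}, \cite{FMP20}]\label{thm:known}
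\leavevmode
\begin{itemize}
\item[(a)]
The space of tight contact structures on $\SS^3$ is equivalent to $\SS^2$.
\item[(b)]
On a solid torus, fix a germ of contact structure along the boundary, convex with
essential non-meridional dividing curves. Consider its tight extensions for which
a convex meridian disk, with Legendrian boundary meeting the dividing set
minimally, has exactly one positive region. They form a contractible space.
\item[(c)]
On $\TT^2\times[0,1]$, consider the invariant neighborhood of a convex torus with
two essential dividing curves. The contact structures isotopic to it relative to
the boundary form a contractible space.
\end{itemize}
\end{theorem}

Part (a) is in \cite{EM21}. Part (c) is the case of an annulus in the theorem of
\cite{FMP20} on Legendrian circle bundles. Part (b) follows from the theorem of
\cite{FMP20} on disks whose boundary satisfies
$\mathrm{tb}+|\mathrm{rot}|=-1$, which says that the space of such disks with a
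fixed characteristic foliation is equivalent to the space of smooth disks.
Indeed, this theorem, the fibration of \cite[Lemma~1.2]{GM17} and the
contractibility of the contact transformation group of a tight ball \cite{EM21}
show that the contact transformation group of the solid torus, relative to the
boundary, is contractible. The diffeomorphism group is contractible too, hence so
is the isotopy class. There is at most one isotopy class because the dividing set
of the disk is prescribed, and a representative is described in
Section~\ref{ss:slopes}.

\section{Convex solid tori in lens spaces}\label{sec:tori}

In this section we fix a contact structure $\xi\in\CS$ on $L$.

\subsection{Slopes and Euler classes}\label{ss:slopes}

Let $K_1$ and $K_2$ be the images in $L$ of the circles $\{z_2=0\}$ and
$\{z_1=0\}$, oriented so as to be positively transverse to $\xi_0$. These
orientations orient the meridian disks and the meridians $m_1$ and $m_2$. We call
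\emph{linear} the images of the tori $\{|z_1|=\text{const}\}$. In angular
coordinates their first homology group is the lattice $\ZZ^2+\ZZ(1/p,q/p)$, with
$m_1=(0,1)$ and $m_2=(1,0)$.

The characteristic foliations of $\xi_0$ on the linear tori have the slopes
$(a,-b)$ with $a,b>0$. These slopes form an open arc $I$, which we order from
$m_1$ to $m_2$. Two rational slopes are \emph{adjacent} if they intersect once,
that is, if they span an edge of the Farey tessellation. Let $s_1$ be the last
slope in $I$ adjacent to $m_1$, and $s_2$ the first one adjacent to $m_2$. Farey
edges do not cross, so $s_1\le s_2$. Equality holds if and only if the lattice
contains $(1/p,-1/p)$, that is, if $q\equiv-1\pmod p$. We then say that $L$ is
\emph{symmetric}. The sphere is symmetric.

The complement $O=L\setminus K_1$ is an open solid torus. Let $\cT$ be the set of
compact solid tori $V\subset O$ such that $O\setminus\Int V$ is a product
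$\TT^2\times[0,\infty)$. We order $\cT$ by inclusion in the interior. Two nested
elements of $\cT$ bound a thickened torus. The first homology group of
$\partial V$, and of any torus parallel to it, is identified with the above
lattice. We write $V^c=L\setminus\Int V$, and we call $V$ \emph{convex} if its
boundary is convex.

Let $V$ be convex. Its boundary has $2m$ parallel dividing curves whose slope
$s(V)$ lies in $I$; otherwise $V$ or $V^c$ would contain a Legendrian curve with
zero twisting which is a meridian of the other one, contradicting tightness. Let
$\gamma_V$ be $m$ times the primitive class of slope $s(V)$, with the sign for
which the intersection numbers
\[ n(V)=\gamma_V\cdot m_2\qquad\text{and}\qquad n(V^c)=\gamma_V\cdot m_1 \]
are both positive. A curve on $\partial V$ is \emph{efficient} if it meets the
dividing set minimally. A convex meridian disk of $V$ with efficient Legendrian
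boundary is divided by $n(V)$ arcs. Let $r_+(V)$ and $r_-(V)$ be its numbers of
positive and negative regions. Then
\[ r_\pm(V)\ge1,\qquad r_+(V)+r_-(V)=n(V)+1, \]
and $r_+(V)-r_-(V)$ is the rotation number of the meridian. So $r_\pm(V)$ does
not depend on the disk. We define $r_\pm(V^c)$ in the same way.

For instance, a linear torus of rational slope in $(L,\xi_0)$ can be perturbed
into a convex torus with any positive even number of dividing curves, and then
$r_+(V)=r_+(V^c)=1$: on each side, the transverse push-off of the Legendrian
meridian is a round meridian, whose self-linking number is $-1$. Perturbing in
the same way the boundary of a rotationally symmetric tight solid torus realizes
any essential non-meridional dividing set with $r_+=1$. Reversing the
coorientation gives $r_-=1$.

Let now $V'\subset\Int V$ be convex solid tori with parallel boundaries. The
relative Euler class of the layer $V\setminus\Int V'$ is a linear form $e$ on
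$H_1(\TT^2)$ \cite[Section~4.2]{Hon00}. Its value on a primitive class is the
rotation number of an efficient Legendrian representative on $\partial V$ minus
that of one on $\partial V'$, both measured in one trivialization of $\xi$ over
the layer. We define two linear forms by
\[ \Delta_\pm(V,V')(c)=(\gamma_V-\gamma_{V'})\cdot c\ \pm\ e(c). \]
They are additive when layers are stacked, and
\begin{equation}\label{eq:Delta}
\begin{aligned}
2\bigl(r_\pm(V)-r_\pm(V')\bigr)&=\Delta_\pm(V,V')(m_2),\\
2\bigl(r_\pm(V^c)-r_\pm(V'^c)\bigr)&=\Delta_\pm(V,V')(m_1).
\end{aligned}
\end{equation}

We call $V$ \emph{standard} if $n(V)=1$. It is then a standard neighborhood of a
Legendrian core. The following proposition collects what we need from the
classification of tight contact structures.

\begin{proposition}[\cite{Gir00,Hon00}]\label{prop:classif}
Let $V$ be convex.
\begin{itemize}
\item[(a)]
Each rational slope in $[s(V),m_2)$ is the slope of a convex torus in $V$,
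parallel to the boundary, with two dividing curves. The same holds in $V^c$ for
the slopes in $(m_1,s(V)]$.
\item[(b)]
If $\partial V$ has two dividing curves and $s_1\le s(V)\le s_2$, then
$r_+(V)=r_+(V^c)=1$.
\item[(c)]
If $N'\subset\Int N$ are standard, then $r_\pm(N'^c)\ge r_\pm(N^c)$. Equality
holds if and only if $\Delta_\pm(N,N')=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) is contained in \cite[Section~4]{Hon00}.

For (b), use (a) to find $V_2\subset V\subset V_1$, where $\partial V_i$ has two
dividing curves of slope $s_i$. The classification on lens spaces says that the
isotopy class of $\xi$ determines that of the layer $V_1\setminus\Int V_2$. This
layer is therefore the one bounded by two perturbed linear tori in $(L,\xi_0)$.
It is universally tight and satisfies $\Delta_+=0$. The two layers into which
$\partial V$ cuts it are universally tight, so each satisfies $\Delta_+=0$ or
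$\Delta_-=0$ \cite[Proposition~5.1]{Hon00}. When $\Delta_-$ vanishes, $\Delta_+$
is twice the difference of the classes $\gamma$ at the two ends. Additivity then
forces $\Delta_+=0$ on both layers. Since $n(V_2)=n(V_1^c)=1$, the claim follows
from \eqref{eq:Delta}.

For (c), the layer is either nonrotative, with $\Delta_+=\Delta_-=0$, or a union
of basic slices between consecutive slopes adjacent to $m_2$. Across each slice,
the number $n$ of the outer solid torus increases, and one of $\Delta_\pm$
vanishes. This gives the inequality. The equality case follows from
\eqref{eq:Delta}, because $\Delta_\pm(N,N')(m_2)=0$.
\end{proof}

\begin{definition}
A standard solid torus $N\in\cT$ is \emph{positive} if $r_+(N^c)=1$,
\emph{negative} if $r_-(N^c)=1$, and \emph{good} if it is positive or negative.
For an open set $W\subset O$, we denote by $\cN(W)\subset\cT$ the ordered set of
good solid tori contained in $W$.

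A convex solid torus $V\in\cT$ is \emph{admissible} if $s(V)\le s_1$, or if
$r_\eps(V)=r_\eps(V^c)=1$ for some sign $\eps$.
\end{definition}

An admissible standard solid torus $N$ is good. This is clear in the second case.
In the first case $s_2\le s(N)\le s_1$, so $s(N)=s_1$ and $n(N^c)=1$.

\subsection{Systems of bypasses}

Let $V\in\cT$ be convex with $n(V)\ge2$. Assume that $\partial V$ is in standard
form and ruled by meridians, and fix a ruling curve $c_0$. A \emph{system} is a
nonempty finite set $\sigma$ of disjoint bypasses in $V$, attached along segments
of ruling curves other than $c_0$. We also write $\sigma$ for their union.

The \emph{sign} of an attaching arc, or of its bypass, is the sign of the region
containing its midpoint in a convex meridian disk bounded by the ruling curve. It
depends only on the dividing curve of $\partial V$ which carries the midpoint,
and it alternates from one dividing curve to the next.

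We denote by $V_\sigma$ the complement in $V$ of a small neighborhood of
$\partial V\cup\sigma$ with convex boundary, as given by the bypass attachment
lemma \cite[Section~3.4]{Hon00}. Such solid tori exhaust
$\Int V\setminus\sigma$. The dividing set of $\partial V_\sigma$ and the layer
$V\setminus\Int V_\sigma$ are determined, up to isotopy, by the dividing set of
$\partial V$ and the attaching arcs. Note that $\partial V_\sigma$ may have more
dividing curves than $\partial V$.

\begin{lemma}\label{lem:pure}
Every system satisfies $n(V_\sigma)<n(V)$. If all the bypasses of $\sigma$ have
sign $-\eps$, then $\Delta_\eps(V,V_\sigma)=0$.
\end{lemma}

\begin{proof}
The bypass moves do not touch $c_0$. So $c_0$ persists as a Legendrian curve on
$\partial V_\sigma$, where it meets the dividing set $2n(V)$ times. Cut the torus
along $c_0$ and consider an attaching arc which is nearest to one side of the
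resulting annulus. The move along this arc creates a dividing arc with both ends
on that side, and the other moves leave this dividing arc alone. Thus $c_0$ is
not efficient on $\partial V_\sigma$, and $n(V_\sigma)<n(V)$. Pushing a Legendrian
curve across a bigon removes two intersection points with the dividing set and
changes its rotation number by $\pm1$. Therefore
\begin{equation}\label{eq:monotone}
r_\pm(V_\sigma)\le r_\pm(V).
\end{equation}
This inequality holds in any tight solid torus.

Suppose now that all the signs are $-\eps$. Let $c$ be a primitive class whose
direction is close to that of $m_2$, with $\gamma_V\cdot c\ge2$. The attaching
arcs are disjoint compact segments. After a small isotopy preserving the dividing
set, they lie on distinct linear curves of class $c$. We also have
$\gamma_{V_\sigma}\cdot c>0$.

Let $X$ be a tight solid torus with meridian $c$, with the same signed dividing
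set as $V$ on its boundary, and with $r_\eps(X)=1$. In a convex meridian disk of
$X$, each region of sign $-\eps$ is a half-disk cut off by one dividing arc, and
it yields a bypass. Taking disjoint meridian disks, we obtain a system $\sigma'$
in $X$ with the same attaching arcs as $\sigma$. By \eqref{eq:monotone},
$r_\eps(X_{\sigma'})=1$. The layers removed from $X$ and from $V$ are the same,
so the first formula of \eqref{eq:Delta}, applied in $X$, gives
$\Delta_\eps(V,V_\sigma)(c)=0$. This holds for two independent classes $c$, hence
the linear form vanishes.
\end{proof}

Applied to a single bypass of sign $\eps$, the lemma shows that $r_{-\eps}$ is
unchanged and that $r_\eps$ decreases. Consequently:
\begin{equation}\label{eq:two}
\text{if $V$ contains a bypass of sign $\eps$ as above, then } r_\eps(V)\ge2 .
\end{equation}

When both signs occur, we use an obstruction found by Honda, Kazez and Mati\'c.
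Say that two disjoint attaching arcs $a,a'$ \emph{span a rectangle} if a half of
$a$, a half of $a'$ and two arcs of the dividing set bound an embedded rectangle
which meets $a\cup a'$ only along these halves, and which has the midpoints of
$a$ and $a'$ at opposite corners. There are two such configurations, mirror
images of each other. One of them is a \emph{pinwheel}: if disjoint bypasses
exist on the given side of the surface along both of its arcs, then the contact
structure is overtwisted \cite{HKM05}.

\begin{lemma}\label{lem:mixed}
If $s(V)\le s_1$ and $\sigma$ contains bypasses of both signs, then
$s(V_\sigma)\le s_1$.
\end{lemma}

\begin{proof}
Take coordinates $(x,y)\in\RR/2m\ZZ\times\RR/\ZZ$ on $\partial V$ in which the
dividing set is $\{x\in\ZZ\}$ and the ruling is linear. We say that an attaching
arc is \emph{centered} at its midpoint.

Suppose first that $m\ge2$. Two arcs centered on consecutive dividing curves cut
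the annulus between these curves into two rectangles. They span both rectangles,
and one of the two is a pinwheel. So there is no such pair of arcs. As both signs
occur, we can find two dividing curves which carry centers, are at distance at
least $3$, and have no center between them. One of the annuli between them meets
no attaching arc. Its core is disjoint from the dividing set of
$\partial V_\sigma$, so $s(V_\sigma)=s(V)$.

Suppose now that $m=1$, and set $s=s(V)$. By \eqref{eq:two} and
Proposition~\ref{prop:classif}(b), we have $s<s_1$. Since $n(V)\ge2$, the slope
$m_2$ lies strictly between two consecutive slopes $s'$ and $\mu$ adjacent to
$s$. We name them so that $s<s'<m_2$; a single bypass then changes $s$ into $s'$
\cite[Lemma~3.15]{Hon00}. Choose the coordinate $y$ so that $\mu$ and $s'$ are the
directions $dy/dx=0$ and $dy/dx=1/2$. The ruling has direction
$dy/dx=\delta\in(0,1/2)$.

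Let $a$ and $a'$ be attaching arcs centered at $(0,y_0)$ and $(1,y_1)$. They cut
the annulus $\{0\le x\le1\}$ into two rectangles, and they span exactly one of
them. It is the rectangle above $a$ if the distance from $y_0$ to $y_1$ in
$\RR/\ZZ$ is greater than $\delta$, and the rectangle below $a$ if this distance
is less than $\delta$. (Distance $\delta$ is excluded since the arcs are
disjoint.) The first configuration occurs in tight manifolds. Indeed, stabilize a
Legendrian knot once positively and once negatively along disjoint subarcs. The
boundary of its standard neighborhood, with meridian $\mu$, then has two bypasses
of opposite signs which are attached in disjoint horizontal annuli, and each of
which changes $s$ into $s'$. So the pinwheel is the second configuration. Hence,
in our system, the heights of any two centers lying on different dividing curves
are at distance greater than $\delta$.

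Among the heights of all the centers, choose two consecutive ones $y_0<y_1$ such
that $y_0$ belongs to a center on $\{x=0\}$ and $y_1$ to a center on $\{x=1\}$.
For small $\eta>0$, consider the closed broken line through
\[ (0,y_0+\eta),\qquad (1,y_1-\eta),\qquad (2,y_0+\eta). \]
Its first segment could only meet an arc centered on $\{x=0\}$ at a height in
$(y_0,y_1-\delta)$, or on $\{x=1\}$ at a height in $(y_0+\delta,y_1)$. Its second
segment could only meet an arc centered on $\{x=1\}$ at a height in
$(y_0-\delta,y_1)$, or on $\{x=0\}$ at a height in $(y_0,y_1+\delta)$. There is
no such arc. We have thus found a curve of slope $\mu$ which meets the dividing
set of $\partial V_\sigma$ in two points. So $s(V_\sigma)$ is equal or adjacent
to $\mu$.

Finally, $m_1$ and $s_1$ span a Farey edge and $m_1<s<s_1$. Hence $\mu$ lies in
the closed arc $[m_1,s_1]$, and therefore in $[m_1,s)$. If $\mu\ne m_1$, all the
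slopes adjacent to $\mu$ lie in $[m_1,s_1]$. If $\mu=m_1$, those which belong to
$I$ are at most $s_1$ by definition. In both cases $s(V_\sigma)\le s_1$.
\end{proof}

\begin{proposition}\label{prop:admissible}
If $V$ is admissible, then so is $V_\sigma$ for every system $\sigma$.
\end{proposition}

\begin{proof}
If $\sigma$ contains both signs, then $r_\pm(V)\ge2$ by \eqref{eq:two}. So
$s(V)\le s_1$, and Lemma~\ref{lem:mixed} applies.

Assume now that all the bypasses have sign $-\eps$. By Lemma~\ref{lem:pure} and
\eqref{eq:Delta},
\begin{equation}\label{eq:constant}
r_\eps(V_{\sigma'})=r_\eps(V)\quad\text{and}\quad
r_\eps(V_{\sigma'}^c)=r_\eps(V^c)\qquad\text{for all }\sigma'\subset\sigma .
\end{equation}
If $V$ satisfies the second condition in the definition of admissibility, the
sign in that condition is $\eps$ by \eqref{eq:two}, and $V_\sigma$ satisfies it
too. It remains to treat the case where $s(V)\le s_1<s(V_\sigma)$.

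Attach the bypasses one at a time. A bypass move on a convex torus either
preserves the slope, or starts and ends with two dividing curves and replaces the
slope by an adjacent one. Farey edges do not cross the edge from $m_1$ to $s_1$.
So at some step we pass from a solid torus $V'$ of slope $s_1$ to a solid torus
$V''$ of adjacent slope $s''>s_1$, both with two dividing curves. As
$n(V'^c)=1$, we have $r_\eps(V'^c)=1$. By \eqref{eq:constant}, it is enough to
show that $r_\eps(V')=1$.

If $L$ is symmetric, this holds because $n(V')=1$. Otherwise $s_1<s_2$, and
$s''\le s_2$ because the edge from $s_1$ to $s''$ does not cross the edge from
$s_2$ to $m_2$. Proposition~\ref{prop:classif}(b) gives $r_+(V''^c)=1$. Since
$s''$ is not adjacent to $m_1$, we get $r_-(V''^c)\ge2$. But $r_\eps(V''^c)=1$ by
\eqref{eq:constant}, so $\eps=+$. Now $r_+(V')=1$ by
Proposition~\ref{prop:classif}(b) again.
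\end{proof}

\subsection{Discretization}

We keep $V$ and $c_0$ as in the previous subsection. Let $\cS$ be the set of
systems, ordered by inclusion; it carries no topology. For a standard solid torus
$N\in\cT$ contained in $\Int V$, let $\cS_N\subset\cS$ be the set of systems
disjoint from $N$. The next lemma is a form of Colin's discretization technique
which is valid for any number of parameters.

\begin{lemma}\label{lem:discretization}
The ordered sets $\cS$ and $\cS_N$ are contractible.
\end{lemma}

\begin{proof}
We treat $\cS_N$. The proof for $\cS$ is the same, with meridian disks in place
of annuli. A finite family of bypasses disjoint from $N$ is also disjoint from a
slightly larger standard solid torus whose boundary is in standard form and ruled
by meridians. So we may assume that $\partial N$ has this form.

Set $Y=V\setminus\Int N$, and choose an annulus in $Y$ bounded by $c_0$ and by a
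ruling curve $c_1$ of $\partial N$. Let $\cE$ be the contractible space of
embeddings isotopic to this annulus relative to the boundary. For
$\sigma\in\cS_N$, let $\cE_\sigma\subset\cE$ be the open set of embeddings which
avoid $\sigma$.

Each $\cE_\sigma$ is contractible. Indeed, choose a vector field supported near
$\sigma$ which is nowhere outward pointing along $\partial V$, is tangent to each
half-disk of $\sigma$, and sweeps this half-disk from its attaching arc out
through the rest of its boundary. Its forward flow fixes $c_0\cup c_1$, maps
$Y\setminus\sigma$ into itself, and maps all of $Y$ into $Y\setminus\sigma$ in
finite time. So the inclusion $\cE_\sigma\to\cE$ is an equivalence.

Fix now $E\in\cE$ and finitely many bypasses disjoint from $E$ and $N$. Take a
parallel copy $E'$ of $E$, bounded by ruling curves, which is disjoint from $E$
and from these bypasses. A small perturbation relative to the boundary makes $E'$
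convex. Its dividing set has $2n(V)\ge4$ endpoints on $\partial V$ and $2$
endpoints on $\partial N$. By the imbalance principle
\cite[Proposition~3.17]{Hon00}, there is a bypass attached along
$E'\cap\partial V$, disjoint from $N$ and contained in an arbitrarily small
neighborhood of $E'$. It is disjoint from $E$ and from all the given bypasses.

The systems $\sigma\in\cS_N$ with $E\in\cE_\sigma$ are the simplices of a
simplicial complex. We have just shown that this complex is nonempty and that
each of its finite subcomplexes lies in a cone. So it is contractible. By
Proposition~\ref{prop:covers}(a),
\[ \cS_N\simeq\hocolim_{\sigma\in\cS_N}\cE_\sigma\simeq\cE , \]
and the lemma follows.
\end{proof}

The knot $K_1$ is in no particular position with respect to $\xi$. Nevertheless
its small neighborhoods have controlled slope.

\begin{lemma}\label{lem:exhaustion}
Every compact subset of $O$ lies in the interior of a convex solid torus
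$V\in\cT$ with $s(V)\le s_1$.
\end{lemma}

\begin{proof}
If $K_1$ is Legendrian, take the complement of a small standard neighborhood. Its
slope lies in $I$ and is adjacent to $m_1$.

Otherwise a segment of $K_1$ is transverse to $\xi$. Near it, choose coordinates
in which the segment is the axis $\{r=0\}$ and $\xi=\ker(dz+r^2d\theta)$.
Consider the contact Hamiltonian $\pm2\pi\chi(z)r^2$, where $\chi$ equals $0$
near one end of the segment and $1$ near the other. Its time-one map is defined
near the axis, fixes the axis, and is the identity near both ends. Extending it
by the identity, we get two germs of contact transformations which fix $K_1$ and
change its framings by $+1$ and $-1$.

Let $U$ be a tubular neighborhood of $K_1$ with convex boundary, small enough for
both germs to embed it into a larger tubular neighborhood of $K_1$. If the slope
of $\partial U$ were greater than $s_1$, then $U$ would contain a parallel convex
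torus of slope $s_1$, by Proposition~\ref{prop:classif}(a). One of the two germs
would send it to a convex torus whose slope is the next one adjacent to $m_1$.
This slope is not in $I$, a contradiction. So we can take $V=L\setminus\Int U$.
\end{proof}

\begin{theorem}\label{thm:poset}
For every $\xi\in\CS$, the ordered set $\cN(O)$ is contractible.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:exhaustion}, it suffices to prove that $\cN(\Int V)$ is
contractible for each admissible $V$. We argue by induction on $n(V)$.

If $n(V)=1$, then $V$ is good. An invariant collar of its boundary provides good
solid tori which exhaust $\Int V$. So $\cN(\Int V)$ is a directed set, and it is
contractible.

Let $n(V)\ge2$. By flexibility in an invariant collar, $\Int V$ is exhausted by
solid tori which are isotopic to $V$ through convex ones and whose boundaries are
in standard form and ruled by meridians. So we may assume that $\partial V$ has
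this form. Consider the relation
\[ R=\{(N,\sigma)\in\cN(\Int V)\times\cS : N\cap\sigma=\emptyset\}. \]
It is stable under making $N$ or $\sigma$ smaller. Its fiber over $N$ is $\cS_N$,
which is contractible by Lemma~\ref{lem:discretization}. Its fiber over $\sigma$
is $\cN(\Int V\setminus\sigma)$, an increasing union of sets
$\cN(\Int V_\sigma)$. Each $V_\sigma$ is admissible by
Proposition~\ref{prop:admissible} and satisfies $n(V_\sigma)<n(V)$ by
Lemma~\ref{lem:pure}. So this fiber is contractible by the induction hypothesis.
By Proposition~\ref{prop:covers}(b), $\cN(\Int V)$ is equivalent to $\cS$, which
is contractible by Lemma~\ref{lem:discretization}.
\end{proof}

\section{Contact structures and contact transformations}\label{sec:main}

\subsection{Comparison with the sphere}

We now let $\xi$ vary. For a nonempty finite chain
$\tau=\{N_0\supset\dots\supset N_k\}$ in $\cT$, let $U_\tau\subset\CS$ be the set
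of contact structures for which all the $N_i$ are good. It is open, since
convexity is an open condition and the numbers $n$ and $r_\pm$ are locally
constant. The chains $\tau$ with $\xi\in U_\tau$ form the barycentric subdivision
of the ordered set $\cN(O)$ associated with $\xi$. Theorem~\ref{thm:poset} and
Proposition~\ref{prop:covers}(a) therefore give
\begin{equation}\label{eq:hocolim}
\CS\simeq\hocolim_\tau U_\tau .
\end{equation}

Let $U_\tau^+$ and $U^-_\tau$ be the open subsets of $U_\tau$ where all the $N_i$
are positive, respectively negative, and let $U^0_\tau=U^+_\tau\cap U^-_\tau$. If
$N_k$ is positive or negative, then so are all the $N_i$, by
Proposition~\ref{prop:classif}(c). Hence $U_\tau=U^+_\tau\cup U^-_\tau$. We write
$\CS^+$, $\CS^-$ and $\CS^0$ for the homotopy colimits of these three families.

\begin{lemma}\label{lem:decomposition}
If $L$ is not symmetric, then $\CS\simeq\CS^+$. If $L$ is symmetric, then $\CS$
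is the homotopy pushout of $\CS^+\leftarrow\CS^0\to\CS^-$, and reversing
coorientations exchanges $\CS^+$ and $\CS^-$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:classif}(a), a standard solid torus $N$ lies in the
interior of a standard solid torus $W$ of slope $s_2$. If $L$ is not symmetric,
then $n(W^c)\ge2$ and $r_+(W^c)=1$. So $r_-(N^c)\ge r_-(W^c)\ge2$, and all the
sets $U^-_\tau$ are empty.

If $L$ is symmetric, it has only one isotopy class of tight contact structures
\cite{Gir00,Hon00}. So reversing coorientations preserves $\CS$, and it exchanges
$r_+$ and $r_-$. Each $U_\tau$ is the homotopy pushout of its two open subsets
$U^\pm_\tau$ along their intersection. Homotopy colimits commute, so the claim
follows from \eqref{eq:hocolim}.
\end{proof}

\begin{proposition}\label{prop:independent}
The weak homotopy type of $\CS^+$ does not depend on $p$ and $q$.
\end{proposition}

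\begin{proof}
Identify $O$ with $\SS^1\times\RR^2$ so as to preserve the orientations of the
manifold and of its core, and to send $s_2$ to the product longitude. The set
$\cT$ no longer depends on $L$. The slopes in $I$ adjacent to $m_2$ become the
longitudes with twisting $\le0$ with respect to the product framing.

Let $G_\tau$ be the space of tight contact structures on $N_0$ for which each
$N_i$ is standard with twisting $\le0$, and $\Delta_+(N_i,N_{i+1})=0$ for $i<k$.
The spaces $G_\tau$ and the restriction maps between them do not depend on $L$.
By Proposition~\ref{prop:classif}(c), restriction to $N_0$ defines maps
\[ U^+_\tau\longrightarrow G_\tau , \]
which are compatible with passing to subchains. It suffices to show that they are
equivalences.

By Lemma~\ref{lem:fibration}(a), they are fibrations. We claim that the fiber
over $\zeta\in G_\tau$ consists of all the extensions of $\zeta$ to $L$ which are
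tight on $N_0^c$ and satisfy $r_+(N_0^c)=1$. By
Proposition~\ref{prop:classif}(c), we only have to check that such an extension
is isotopic to $\xi_0$. The foliations of $\partial N_0$ which are divided by two
curves of a given slope form a connected space. Given such a foliation, the tight
structure on $N_0$ and the tight structure on $N_0^c$ with $r_+=1$ are unique up
to isotopy. So the glued contact structures with a given slope on $\partial N_0$
are all isotopic. A perturbed linear torus of this slope shows that one of them
is isotopic to $\xi_0$. This proves the claim, and the fiber is contractible by
Theorem~\ref{thm:known}(b).
\end{proof}

\begin{lemma}\label{lem:circle}
If $L$ is symmetric, then $\CS^0$ is equivalent to a circle, and reversing
coorientations induces the identity on its fundamental group.
\end{lemma}

\begin{proof}
A standard solid torus is both positive and negative exactly when its slope is
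$s_1=s_2$. Let $\cF_i$ be the space of foliations of $\partial N_i$ divided by
two curves of this slope. The foliations with a given signed dividing set form a
contractible space, and so do the dividing sets of a given foliation
\cite[Section~1]{GM17}. Hence $\cF_i$ is equivalent to the space of positions of
the positive annulus in $\partial N_i$, which is equivalent to a circle.
Reversing coorientations moves this annulus halfway around the torus, so it acts
trivially on $\pi_1\cF_i$.

By Lemma~\ref{lem:fibration}(b), the map $U^0_\tau\to\cF_0\times\dots\times\cF_k$
is a fibration. Its fiber is equivalent to a product with one factor for each
piece of $L$ cut along the $\partial N_i$. The two solid tori $N_k$ and $N_0^c$
give contractible factors by Theorem~\ref{thm:known}(b). Each of the $k$ layers
gives the space of nonrotative tight structures on a thickened torus with two
dividing curves on each side. The components of this space are indexed by their
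holonomy in $\ZZ$, which changes by $\pm1$ when the dividing set of either side
is moved once around the torus \cite[Section~4.3]{Hon00}. They are contractible
by Theorem~\ref{thm:known}(c).

Thus $U^0_\tau$ is equivalent to the connected covering space of
$(\SS^1)^{k+1}$ associated with the diagonal subgroup $\ZZ\subset\ZZ^{k+1}$. Each
projection $U^0_\tau\to\cF_i$ is an equivalence, and hence so is each inclusion
$U^0_\tau\to U^0_{\tau'}$ for $\tau'\subset\tau$. Moreover $\cT$ is directed, so
the set of its chains is contractible. It follows that $U^0_{\{N\}}\to\CS^0$ is
an equivalence for any $N\in\cT$, and both assertions are proved.
\end{proof}

\begin{theorem}\label{thm:CS}
The space $\CS$ is contractible if $q\not\equiv-1\pmod p$, and equivalent to
$\SS^2$ if $q\equiv-1\pmod p$.
\end{theorem}

\begin{proof}
Consider first $L=\SS^3$, for which $\CS\simeq\SS^2$ by
Theorem~\ref{thm:known}(a). By Lemmas~\ref{lem:decomposition}
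and~\ref{lem:circle}, $\SS^2$ is equivalent to the homotopy pushout of two copies
of one map $\SS^1\to\CS^+$. Folding these copies together shows that $\CS^+$ is a
retract of $\SS^2$ up to homotopy. So $\CS^+$ is simply connected and has no
homology in degrees greater than $2$. The Mayer--Vietoris sequence gives an
injection
\[ H_2(\CS^+)\oplus H_2(\CS^+)\longrightarrow H_2(\SS^2)=\ZZ , \]
so $H_2(\CS^+)=0$. Hence $\CS^+$ is contractible.

By Proposition~\ref{prop:independent}, $\CS^+$ is contractible for every lens
space. Lemmas~\ref{lem:decomposition} and~\ref{lem:circle} now show that $\CS$ is
contractible if $L$ is not symmetric, and that it is the suspension of a circle
if $L$ is symmetric.
\end{proof}

\subsection{The contact transformation group}

\begin{theorem}\label{thm:group}
The inclusion $\cU\to\D(L;\xi_0)$ is an equivalence.
\end{theorem}

\begin{proof}
Let $\D^+(L)$ be the group of orientation preserving diffeomorphisms of $L$, and
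$G=N_{\SO(4)}(C)/C$ its subgroup of isometries. The inclusion $G\to\D^+(L)$ is an
equivalence: this is proved in \cite{Hat83} for $p=1$, in \cite{HKMR12} for
$p\ge3$, and in \cite{BK19} for $p=2$. The stabilizer of $\xi_0$ in $G$ is $\cU$.
We get a map of fibrations
\[
\begin{array}{ccccc}
\cU & \longrightarrow & G & \longrightarrow & G\cdot\xi_0\\
\downarrow & & \downarrow & & \downarrow\\
\D(L;\xi_0) & \longrightarrow & \D^+(L) & \longrightarrow & \D^+(L)\cdot\xi_0,
\end{array}
\]
and it is enough to prove that the right vertical arrow is an equivalence. It is
surjective on connected components because the middle arrow is.

The positive orthogonal complex structures on $\RR^4$ form a $2$-sphere, and each
of them, $J$, defines a contact structure $\xi_J$ on $\SS^3$. The elements of
$G\cdot\xi_0$ come from complex structures which commute with $C$. The generator
of $C$ acts on the $2$-sphere by a rotation of angle $2\pi(1+q)/p$.

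If $q\not\equiv-1\pmod p$, this rotation has only two fixed points. So
$G\cdot\xi_0$ consists of $\xi_0$ and of its image under complex conjugation,
which is $\xi_0$ with the opposite coorientation. These two structures are not
isotopic: by Proposition~\ref{prop:classif}(b), a solid torus $V$ with two
dividing curves of slope $s_1$ has $r_+(V)=1<r_-(V)$ for every structure in
$\CS$, and reversing the coorientation exchanges these numbers. Hence
$\D^+(L)\cdot\xi_0$ has two components. Each contains one point of $G\cdot\xi_0$
and is contractible by Theorem~\ref{thm:CS}.

If $q\equiv-1\pmod p$, then $C\subset\SU(2)$ commutes with the other $\SU(2)$
factor of $\SO(4)$, and $G\cdot\xi_0$ is the whole $2$-sphere. Therefore
$\D^+(L)\cdot\xi_0=\CS$. Taking the positive unit normal to a contact structure
at a fixed point of $L$ defines a map $\CS\to\SS^2$ whose restriction to
$G\cdot\xi_0$ is a diffeomorphism. Since $\CS\simeq\SS^2$ by
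Theorem~\ref{thm:CS}, the inclusion $G\cdot\xi_0\to\CS$ has degree $\pm1$ and is
an equivalence.
\end{proof}

\begin{corollary}\label{cor:sphere}
The rotations of $\SS^2$ and the geodesic flow define an equivalence from
$\SO(3)\times\SO(2)$ to the contact transformation group of the unit cotangent
bundle of $\SS^2$.
\end{corollary}

\begin{proof}
This contact manifold is $(L(2,1),\xi_0)$. The group $\cU=\U(2)/\{\pm1\}$ is the
product of $\SU(2)/\{\pm1\}$, which acts by lifted rotations, and of
$\U(1)/\{\pm1\}$, which acts by the geodesic flow.
\end{proof}

\begin{corollary}\label{cor:legendrian}
Let $\Lambda$ be a parametrized Legendrian knot in $(L,\xi_0)$ which is smoothly
isotopic to $K_1$ or $K_2$ and has maximal twisting among such representatives of
its knot type. The connected component of $\Lambda$ in the space of Legendrian
embeddings is equivalent to the identity component of $\cU$.
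\end{corollary}

\begin{proof}
The two cores play symmetric roles, so assume that $\Lambda$ is isotopic to
$K_2$. A standard neighborhood $N$ of $\Lambda$ has slope $s_2$, and
$r_+(N^c)=1$ by Proposition~\ref{prop:classif}(b). As explained after
Theorem~\ref{thm:known}, the contact transformation group of $N^c$ relative to
the boundary is then contractible.

By the Legendrian isotopy extension theorem, $\phi\mapsto\phi\circ\Lambda$ is a
fibration from $\D(L;\xi_0)$ onto a union of components of the space of
Legendrian embeddings. Its fiber is the group of contact transformations fixing
$\Lambda$ pointwise. This group is equivalent to that of the transformations
which are the identity near $\Lambda$ (see \cite{FMP20,FM23}), so it is
contractible. The fibration is therefore an equivalence onto its image, and
Theorem~\ref{thm:group} concludes the proof.
\end{proof}

\begin{thebibliography}{HKMR12}

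\bibitem[BK19]{BK19}
R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of
metrics}, arXiv:1909.08710.

\bibitem[Col97]{Col97}
V.~Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les
vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{324} (1997), 659--663.

\bibitem[EM21]{EM21}
Y.~Eliashberg and N.~Mishachev, \emph{The space of tight contact structures on
$\RR^3$ is contractible}, arXiv:2108.09452.

\bibitem[FM23]{FM23}
E.~Fern\'andez and H.~Min, \emph{Spaces of Legendrian cables and Seifert fibered
links}, arXiv:2310.12385.

\bibitem[FMP20]{FMP20}
E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas, \emph{Spaces of tight
contact structures in dimension 3}, arXiv:2012.14948.

\bibitem[Gir91]{Gir91}
E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv.
\textbf{66} (1991), 637--677.

\bibitem[Gir00]{Gir00}
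E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des
feuilletages de surfaces}, Invent. Math. \textbf{141} (2000), 615--689.

\bibitem[Gir01]{Gir01}
E.~Giroux, \emph{Sur les transformations de contact au-dessus des surfaces},
Essays on geometry and related topics, Monogr. Enseign. Math. \textbf{38}, 2001,
329--350.

\bibitem[GM17]{GM17}
E.~Giroux and P.~Massot, \emph{On the contact mapping class group of Legendrian
circle bundles}, Compos. Math. \textbf{153} (2017), 294--312; arXiv:1506.01162.

\bibitem[Hat76]{Hat76}
A.~Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible
$3$-manifolds}, Topology \textbf{15} (1976), 343--347.

\bibitem[Hat83]{Hat83}
A.~Hatcher, \emph{A proof of the Smale conjecture,
$\mathrm{Diff}(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. \textbf{117} (1983),
553--607.

\bibitem[HKM05]{HKM05}
K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Pinwheels and bypasses}, Algebr. Geom.
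Topol. \textbf{5} (2005), 769--784.

\bibitem[HKMR12]{HKMR12}
S.~Hong, J.~Kalliongis, D.~McCullough and J.~H.~Rubinstein,
\emph{Diffeomorphisms of elliptic $3$-manifolds}, Lecture Notes in Math.
\textbf{2055}, Springer, 2012.

\bibitem[Hon00]{Hon00}
K.~Honda, \emph{On the classification of tight contact structures. I}, Geom.
Topol. \textbf{4} (2000), 309--368.

\bibitem[Lur17]{Lur17}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Min22]{Min22}
H.~Min, \emph{The contact mapping class group and rational unknots in lens
spaces}, preprint, 2022.

\bibitem[Qui78]{Qui78}
D.~Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of
a group}, Adv. Math. \textbf{28} (1978), 101--128.

\end{thebibliography}

\end{document}
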